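\documentclass[11pt]{report}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\providecommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\mh}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\isom}{\xrightarrow{\;\sim\;}}
\newcommand{\inp}[2]{\langle #1 , #2 \rangle}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Modf}{\mathrm{Mod}_f}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\xnr}{X_{\mathrm{nr}}}
\newcommand{\hH}{\widehat{\mathcal H}}
\newcommand{\hJ}{\widehat{\mathcal J}}
\newcommand{\hO}{\widehat{\mathcal O}}
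\newcommand{\matje}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\begin{document}

\ \vspace{1cm}
\begin{center}
\huge \textbf{Hecke algebras and Schwartz algebras\\ in bivariant $K$-theory}\\[1cm]
\normalsize Claude. Autonomous unpublished manuscript \\[3cm]
\end{center}

\begin{minipage}{12cm}
\textbf{Abstract.}\\
We prove that, for every reductive $p$-adic group $G$, the inclusion of the Hecke
algebra $\mc H (G)$ in the Schwartz algebra $\mc S (G)$ is invertible in bivariant
$K$-theory. It therefore induces an isomorphism in every homology theory that is
excisive, stable and invariant under smooth homotopies. The case of periodic cyclic
homology is a theorem of Solleveld.

The proof passes through the asymptotic Hecke algebra $\mc J (G)$ of Braverman and
Kazhdan. We show that the Langlands classification gives a semiorthogonal
decomposition of every Bernstein block, whose pieces are described by $\mc J (G)$.
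As a second consequence, $\mc H (G) \to \mc J (G)$ is an isomorphism on Hochschild
homology, cyclic homology and algebraic $K$-theory, in all degrees.
\end{minipage}

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

A locally compact group has many convolution algebras, and one would like to know which
of their invariants depend on the choice. The group $\Z$ shows what can be hoped for. Its
group algebra $\C [z,z^{-1}]$ and its Schwartz algebra $C^\infty (S^1)$ have different
spectra and different Hochschild homology. However, $S^1$ is a deformation retract of
$\C^\times$, so a homotopy invariant theory should not tell these algebras apart.

Let $G$ be the group of rational points of a connected reductive group over a
non-Archimedean local field of any characteristic. The two algebras to be compared are now the
Hecke algebra $\mc H (G)$ and Harish-Chandra's Schwartz algebra $\mc S (G)$.
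Solleveld \cite[Theorem 3.3]{Sol1} proved that the inclusion induces an isomorphism on
periodic cyclic homology:
\begin{equation}\label{eq:0.1}
HP_* (\mc H (G)) \isom HP_* (\mc S (G)) \,.
\end{equation}
Much has since been learned about the individual algebras. Solleveld computed the Hochschild
homology of both, which gives another route to \eqref{eq:0.1} \cite{Sol2}. The $K$-theory of
$C_r^* (G)$, related to the Bruhat--Tits building by Lafforgue \cite{Laf}, has been determined
in spectral terms, torsion included \cite{Sol3,ClCr}. Bartels and L\"uck \cite{BaLu} expressed
the algebraic $K$-theory of $\mc H (G)$ in terms of the building, and T\"onies \cite{Ton}
studied it for Bernstein blocks in rank one. To our knowledge, the direct comparisons of the
homology of $\mc H (G)$ and $\mc S (G)$ have all been made with complex coefficients and for one
theory at a time.

The strongest form that \eqref{eq:0.1} could take is invertibility in the bivariant
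$K$-theory $kk$ of Cuntz \cite{Cun1,CMR}, the universal theory with the formal
properties of $HP_*$. Our main result, Theorem \ref{thm:main}, is that this holds:
\begin{equation}\label{eq:0.2}
\mc H (G) \to \mc S (G) \quad \text{is a $kk$-equivalence.}
\end{equation}
In other words, \eqref{eq:0.1} remains true if $HP_*$ is replaced by any functor on
complete bornological algebras which satisfies excision, stability and smooth homotopy
invariance. This covers integral theories such as topological $K$-theory, analytic and local
cyclic homology, and all of these with an arbitrary coefficient algebra.
\\[1mm]

We factor \eqref{eq:0.2} through the asymptotic Hecke algebra of Braverman and Kazhdan
\cite{BrKa}:
\[
\mc H (G) \subset \mc J (G) \subset \mc S (G) \,.
\]
The second inclusion is the subject of Chapter 1. There we consider a finite group $W$
acting on a complex torus $X$ with maximal compact subgroup $X_u$, and we give a condition
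under which
\begin{equation}\label{eq:0.3}
M_n (\mc O (X))^W \to M_n (C^\infty (X_u))^W
\end{equation}
is a $kk$-equivalence. For $HP_*$ such maps were treated in \cite[\S 1.4]{Sol1}. That
argument uses the Chern character and the comparison of algebraic with smooth de Rham cohomology,
which are not available for a general theory. We use tensor powers of the Toeplitz extension
instead.

The first inclusion is studied in Chapter 2. Up to Morita equivalence a Bernstein block of
$\mc H (G)$ is a unital algebra $\mc H$, and in \cite[\S 2.4]{Sol1} it is filtered by ideals
$\mc H_i$ according to the Langlands classification. The corresponding block of $\mc J (G)$
is a direct sum of algebras $\mc J_i$. The subquotients $\mc H_{i-1} / \mc H_i$ are
nonunital and have small centers, which causes most of the difficulty in \cite{Sol1}.
We prove in Theorem \ref{thm:ideal} that
\begin{equation}\label{eq:0.4}
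\mc H_{i-1} / \mc H_i \text{ is a left ideal of } \mc J_i \,,
\text{ and generates } \mc J_i \text{ as a right ideal.}
\end{equation}
Thus each subquotient is Morita equivalent to $\mc J_i$.
\\[1mm]

Statement \eqref{eq:0.4} also settles the comparison for theories that are not homotopy
invariant. For those $\mc S (G)$ is too large, already when $G = GL_1$, and $\mc J (G)$ has
to take its place. We deduce from \eqref{eq:0.4} a semiorthogonal decomposition of the
category of perfect $\mc H$-modules, and from that isomorphisms
\begin{equation}\label{eq:0.5}
HH_* (\mc H (G)) \isom HH_* (\mc J (G)) \,, \qquad
K_*^{\mr{alg}} (\mc H (G)) \isom K_*^{\mr{alg}} (\mc J (G)) \,,
\end{equation}
see Theorem \ref{thm:additive}. In particular the algebraic $K$-theory of $\mc H (G)$ splits
according to the components of the tempered dual, although the algebra itself does not.
For Hochschild homology such a splitting was found in \cite[Theorem E]{Sol2}.

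Some cases of the first isomorphism in \eqref{eq:0.5} were known. In degree zero it was
established for the Iwahori block of a split group in \cite{BDD}, and over fields of
characteristic zero by Suzuki \cite{Suz}, who also classified the simple $\mc J (G)$-modules.
Dawydiak \cite{Daw2} showed that the Hochschild homologies agree in all degrees for inner
forms of $GL_n$. For the Iwahori block of a split group, $\mc J (G)$ gives Lusztig's asymptotic
algebra, and \eqref{eq:0.4} is close to the description of that algebra through
two-sided cells \cite{BKK} and to affine cellularity \cite{KoXi}. Our proof does not use cells or
types. It is modelled on the usual arguments for highest weight categories, compare
\cite{Kle}, with second adjointness as the main tool.

In Section \ref{sec:example} we work out a block of $SU_3$. It shows that the algebras of
$K$-biinvariant functions, for which \eqref{eq:0.2} holds when $K$ is sufficiently small in a given
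block, cannot be compared for arbitrary compact open $K$. The assembly maps of \cite{Laf} and
\cite{BaLu} are neither used nor reproved in this paper.

\chapter{Comparison theorems in bivariant $K$-theory}

\section{Homology theories}

In this chapter an algebra is a complete bornological $\C$-algebra, and $\hot$ is the
completed bornological tensor product \cite{Mey,CMR}. Homomorphisms are bounded, but need not be
unital. Algebras of countable dimension carry the fine bornology, so that for them $\hot$ is the
algebraic tensor product. Fr\'echet algebras carry the precompact bornology. An extension is
admissible if it has a bounded linear section.

Let $M_\infty$ and $\mf K$ be the algebras of finite, respectively rapidly decreasing,
matrices indexed by $\Z_{\geq 0}$. We denote the matrix units by $e_{kl}$, and we call
$b \mapsto e_{00} \otimes b$ the corner embedding.
By a \emph{homology theory} we mean a sequence of functors $E_n \; (n \in \Z)$ from algebras
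to an abelian category, such that
\begin{itemize}
\item every admissible extension has a natural long exact sequence,
\item smoothly homotopic homomorphisms induce the same map,
\item the corner embeddings $B \to \mf K \hot B$ induce isomorphisms.
\end{itemize}
Periodic, analytic and local cyclic homology are examples \cite{Mey}. So are the functors
$kk_* (C,?)$, for any of the bivariant $K$-theories of \cite[Chapter 7]{CMR}. If $E_*$ is a
homology theory, then so is $E_* (? \hot C)$. Cohomology theories are included, by passing to
the opposite abelian category.

We call a homomorphism a \emph{$kk$-equivalence} if it induces an isomorphism in every homology
theory. By the Yoneda lemma it is then invertible in $kk$. If two of the three maps in a
morphism of admissible extensions are $kk$-equivalences, then so is the third, by the five
lemma.

The next lemma is a version of Cuntz's Morita invariance \cite{Cun2}.

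\begin{lem}\label{lem:morita}
Let $B$ be an ideal in an algebra $\tilde B$, and let $(a_k)_{k \geq 1}$ and $(b_k)_{k \geq 1}$
be sequences in $\tilde B$. Assume that $S a_k = b_k S = 0$ for almost all $k$ whenever
$S \subset B$ is bounded, and that $\sum_k x a_k b_k y = xy$ for all $x,y \in B$.
\begin{description}
\item[a)] The homomorphism $\theta : B \to M_\infty (B)$,
$\theta (x) = \sum_{k,l \geq 1} e_{kl} \otimes b_k x a_l$, is smoothly homotopic to the corner
embedding.
\item[b)] For every algebra $C$, the corner embedding $C \to M_\infty (C)$ is a $kk$-equivalence.
\item[c)] Let $B_0 \subset B$ be a closed subalgebra which contains $b_k B a_l$, $b_k B_0$ and
$B_0 a_l$ for all $k,l$. Then $B_0 \to B$ is a $kk$-equivalence.
\end{description}
\end{lem}
\emph{Proof.}
a) For $t \in [0,\pi /2]$ put $a_0 (t) = b_0 (t) = \cos t$, and $a_k (t) = a_k \sin t$,
$b_k (t) = b_k \sin t$ for $k \geq 1$. Then $\sum_{k \geq 0} x a_k (t) b_k (t) y = xy$, so
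$x \mapsto \sum_{k,l \geq 0} e_{kl} \otimes b_k (t) x a_l (t)$ is the required homotopy.\\
b) Apply a) to $M_\infty (C)$, with $a_k = e_{k-1,0}$ and $b_k = e_{0,k-1}$. It shows that the
corner embedding $M_\infty (C) \to \mf K \hot M_\infty (C)$ is homotopic to a map that factors
through the inclusion $M_\infty (C) \to \mf K \hot C$. Hence that inclusion induces a monomorphism
on $E_*$. Its composition with $C \to M_\infty (C)$ induces an isomorphism, so both maps do.\\
c) Now $\theta$ takes values in $M_\infty (B_0)$, and the homotopy from a) maps $B_0$ into
$M_\infty (B_0)$. By a) and b), both $B \to M_\infty (B_0) \to M_\infty (B)$ and
$B_0 \to B \to M_\infty (B_0)$ are $kk$-equivalences. Hence so are $B \to M_\infty (B_0)$ and
$B_0 \to B. \qquad \Box$
\\[2mm]

Part c) applies to $B \subset M_n (B)$, and to a corner $pBp$ in a unital algebra $B = BpB$.
It also applies to a closed left ideal $\mc I$ in a unital algebra $B = \mc I B$: write
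$1 = \sum a_k b_k$ with $a_k \in \mc I$. It will be important that the hypotheses of the lemma
pass to countable direct sums, by taking the union of the sequences.

\section{Monomial actions}

We want to compare $\C [z,z^{-1}]$ with $C^\infty (S^1)$ in a way that survives taking tensor
powers and permuting the factors. Consider algebras $B$ with an action of the group $S^1$.
Choose a homology theory $E_*$, an integer $N \geq 1$, a finite group $H$ with a
homomorphism $H \to (S^1)^N \rtimes S_N$, and an $H$-algebra $C$. We call
\[
F (B) = E_* \big( (B^{\hot N} \hot C) \rtimes H \big)
\]
a test functor of degree $N$. An $S^1$-equivariant homomorphism is a \emph{strong equivalence}
if every test functor turns it into an isomorphism. We let $\lambda \in S^1$ act on $M_\infty$
and $\mf K$ by $e_{kl} \mapsto \lambda^{k-l} e_{kl}$.

\begin{lem}\label{lem:strong}
\begin{description}
\item[a)] Test functors are invariant under equivariant smooth homotopies.
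\item[b)] The corner embeddings $B \to M_\infty \hot B$ and $B \to \mf K \hot B$ are strong
equivalences.
\item[c)] If two of the three maps in an equivariant morphism of admissible extensions are strong
equivalences, then so is the third.
\end{description}
\end{lem}
\emph{Proof.}
a) Take the $N$-th tensor power of the homotopy and restrict it to the diagonal of the
parameter cube.\\
b) Let $\mf L$ be $M_\infty$ or $\mf K$. The group $H$ acts on $\mf L^{\hot N}$ by conjugation
with a monomial representation $U$ on the basis $\Z_{\geq 0}^N$, which fixes the basis vector $0$.
For an $H$-algebra $C'$, the formula $(x \otimes c) h \mapsto x U_h \otimes c h$ defines an
isomorphism
\[
(\mf L^{\hot N} \hot C') \rtimes H \cong \mf L^{\hot N} \hot (C' \rtimes H)
\cong \mf L \hot (C' \rtimes H) \,.
\]
For $C' = B^{\hot N} \hot C$ it turns the map in question into the corner embedding of
$C' \rtimes H$.\\
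c) We show by induction on $N$ that the third map is inverted by all test functors of degree $N$.
Let $0 \to I \to B \to Q \to 0$ be either of the extensions. Filter $B^{\hot N}$ by the
$H$-stable ideals spanned by tensors with at least $k$ factors in $I$. This filtration is
admissible, and its $k$-th subquotient is
\[
\bigoplus\nolimits_{S \subset \{1,\ldots,N\} ,\, |S| = k} I^{\hot S} \hot Q^{\hot S^c} .
\]
After applying $(? \hot C) \rtimes H$, this becomes a finite direct sum of matrix algebras over the
algebras $(I^{\hot S} \hot Q^{\hot S^c} \hot C) \rtimes H_S$, where $H_S$ is the stabilizer of $S$.

Suppose that $0 < k < N$. We can carry out the given morphism first on $I^{\hot S}$ and then on
$Q^{\hot S^c}$, each time regarding the other factors as coefficients. Both steps are
$kk$-equivalences, by assumption or by the induction hypothesis. The remaining subquotients are
$I^{\hot N}$ and $Q^{\hot N}$, so the five lemma completes the induction step. $\qquad \Box$

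\begin{thm}\label{thm:monomial}
The inclusion $\C [z,z^{-1}] \to C^\infty (S^1)$ is a strong equivalence. In particular, if a
finite group $H$ acts on $Y = (\C^\times)^N$ through $(S^1)^N \rtimes S_N$, then
\[
(\mc O (Y) \rtimes H) \hot C \to (C^\infty (Y_u) \rtimes H) \hot C
\]
is a $kk$-equivalence for every algebra $C$.
\end{thm}
\emph{Proof.}
Let $\mc T$ be the unital algebra generated by $v$ and $v^*$ with the relation $v^* v = 1$. Let
$\mc T^\infty$ be the smooth Toeplitz algebra \cite{Cun1}, which consists of the sums
$\sum c_{kl} v^k v^{*l}$ with rapidly decreasing coefficients. We give $v$ weight $1$ and $v^*$
weight $-1$ for $S^1$, and we write $e = 1 - v v^*$, $e_{kl} = v^k e v^{*l}$. There is a
morphism of admissible extensions
\[
\begin{array}{ccccccccc}
0 & \to & M_\infty & \to & \mc T & \to & \C [z,z^{-1}] & \to & 0 \\
 & & \downarrow & & \downarrow & & \downarrow & & \\
0 & \to & \mf K & \to & \mc T^\infty & \to & C^\infty (S^1) & \to & 0
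\end{array}
\]
The left vertical map is a strong equivalence by Lemma \ref{lem:strong}.b. Let $(T,\mf L)$ be
$(\mc T ,M_\infty)$ or $(\mc T^\infty ,\mf K)$. By Lemma \ref{lem:strong}.c it suffices to show
that the unit map $j : \C \to T$ is a strong equivalence in both cases. We follow Cuntz's proof of Bott
periodicity, in the gauge invariant form due to Pimsner \cite{Pim}. Test functors are not
additive, so the argument has to be arranged without differences of homomorphisms.

For $B = \C$ and $B = T$ we define an algebra and two equivariant homomorphisms:
\[
\begin{array}{l}
D_B = \{ (a,y) \in T \oplus (T \hot B) : y - a \otimes 1 \in \mf L \hot B \} \,, \\
\pi_B : T \to D_B \,, \quad \pi_B (a) = (a, a \otimes 1) \,, \\
\rho_B : T \oplus B \to D_B \,, \quad \rho_B (a,b) = (a, v a v^* \otimes 1 + e \otimes b) \,.
\end{array}
\]
Both $T \oplus B$ and $D_B$ are split extensions of $T$. The map $\rho_B$ is the identity on the
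quotient $T$ and the corner embedding on the ideal $B$, so it is a strong equivalence.

We claim that $\pi_T$ is equivariantly homotopic to $\rho_T \circ (\id ,\id)$. For
$t \in [0,\pi /2]$ put
\begin{align*}
v_t & = v (1-e) \otimes 1 + \cos t \; v e \otimes 1 + \sin t \; e \otimes v \,, \\
v^*_t & = (1-e) v^* \otimes 1 + \cos t \; e v^* \otimes 1 + \sin t \; e \otimes v^* \,.
\end{align*}
These elements have weights $1$ and $-1$, and $v_t^* v_t = 1$. Hence $v \mapsto (v,v_t)$,
$v^* \mapsto (v^*, v_t^*)$ defines a smooth family of unital equivariant homomorphisms
$\mc T \to D_T$, with the required endpoints. The formula
\[
v_t^m = v^m (1-e) \otimes 1 + \sin^m t \; e \otimes v^m +
\sum\nolimits_{k=0}^{m-1} \cos t \, \sin^k t \; v^{m-k} e \otimes v^k
\]
and its adjoint show that the powers of $(v,v_t)$ and $(v^*,v_t^*)$ grow polynomially in each
seminorm of $C^\infty ([0,\pi /2] ; D_{\mc T^\infty})$. So for $T = \mc T^\infty$ the homotopy
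extends continuously to $\mc T^\infty$. This proves the claim.

Let $F$ be a test functor and put
$\kappa = F(\mr{pr}_2) F(\rho_\C)^{-1} F(\pi_\C) : F(T) \to F(\C)$.
From $\pi_\C \circ j = \rho_\C \circ (j,\id)$ we get $\kappa F(j) = \id$. The map
$D_\C \to D_T$ induced by $j$ carries $\pi_\C$ to $\pi_T$ and $\rho_\C$ to
$\rho_T \circ (\id \oplus j)$. With the claim this gives
\[
F(j) \kappa = F(\mr{pr}_2) F(\rho_T)^{-1} F(\pi_T) = F(\mr{pr}_2) F(\id ,\id) = \id \,.
\qquad \Box
\]

\section{The general case}
\label{sec:general}

Let $X$ be a complex algebraic torus with maximal compact subgroup $X_u$. Let $W$ be a finite group
of transformations of $X$, each of which is a group automorphism followed by a translation by an
element of $X_u$. We assume that $W$ acts on $\mc E = M_n (\mc O (X))$ by
\begin{equation}\label{eq:action}
w \cdot f = u_w (f \circ w^{-1}) u_w^{-1} \,, \qquad u_w \in GL_n (\mc O (X)) \,.
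\end{equation}
Then $W$ also acts on $\mc E^\infty = M_n (C^\infty (X_u))$, in which $\mc E$ is dense.

\begin{lem}\label{lem:extend}
Every $\mc O (X)^W$-linear map $\phi : \mc O (X) \to \mc O (X)$ extends to a continuous
endomorphism of $C^\infty (X_u)$.
\end{lem}
\emph{Proof.}
The extension $\C (X) / \C (X)^W$ is Galois with group $W$. Hence there are $g \neq 0$ and $g_w$
in $\mc O (X)$ such that $g \phi (f) = \sum_w g_w (f \circ w^{-1})$ for all $f$. The right hand side
defines a continuous operator on $C^\infty (X_u)$, which maps the dense subspace $\mc O (X)$ into
$g C^\infty (X_u)$. By {\L}ojasiewicz's division theorem, the principal ideal generated by a real
analytic function is closed \cite[Chapter VI]{Mal}. So the operator takes all its values in
$g C^\infty (X_u)$, and division by $g$ is continuous on that ideal by the open mapping theorem.
$\qquad \Box$

\begin{thm}\label{thm:torus}
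Suppose that $\mc E$ is projective as a left $\mc E^W$-module. Then
$\mc E^W \to (\mc E^\infty)^W$ is a $kk$-equivalence. So is the direct sum of countably many such
maps, provided they all have the same $X$ and $W$.
\end{thm}
\emph{Proof.}
We make four reductions. Each of them shows that the map induced on $E_*$ by one inclusion is a
retract of the map induced by the next.

\emph{Step 1. We may replace $\mc E^W$ by $\mc E \rtimes W$.}
Let $p = |W|^{-1} \sum_w w$ and define $\alpha : \mc E^W \to \mc E \rtimes W$ by
$\alpha (y) = y p$. Choose finitely many $x_k \in \mc E$ and left $\mc E^W$-linear maps
$\phi_k : \mc E \to \mc E^W$ such that $x = \sum_k \phi_k (x) x_k$ for all $x \in \mc E$. The
algebra $\mc E \rtimes W$ acts on $\mc E$ from the right, by $x \cdot (y w) = w^{-1} \cdot (xy)$, and
this commutes with left multiplication by $\mc E^W$. Therefore
\[
\beta : \mc E \rtimes W \to M_\infty (\mc E^W) \,, \qquad
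\beta (r) = \big( \phi_l (x_k \cdot r) \big)_{k,l}
\]
is a homomorphism. By Lemma \ref{lem:extend}, applied to matrix entries, the $\phi_l$ extend
continuously to $\mc E^\infty$. So $\alpha$ and $\beta$ extend to the smooth algebras. Let $b_k$ be
the $W$-average of $x_k$ and put $a_l = \phi_l (1)$. Then
\[
\beta \alpha (y) = (b_k y a_l)_{k,l} \qquad \text{and} \qquad \sum\nolimits_k a_k b_k = 1 \,.
\]
By Lemma \ref{lem:morita}, $\beta \alpha$ induces the same isomorphism as the corner embedding, for
$\mc E^W$ as well as for $(\mc E^\infty)^W$.

\emph{Step 2. We enlarge the torus.}
The character lattice $\Lambda = \mc O (X)^\times / \C^\times$ is a $\Z [W]$-module. Since
$\mh Q [W]$ is semisimple, there are a $W$-lattice $\Lambda'$ and an equivariant embedding
$\Lambda \oplus \Lambda' \to \Z [W]^r$ of finite index, for some $r$. Let $X'$ be the torus with
character lattice $\Lambda'$, on which $W$ acts by group automorphisms, and put
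$\mc E' = \mc E \otimes \mc O (X')$. Evaluation at the fixed point $1 \in X'$ exhibits
$\mc E \rtimes W$ as a retract of $\mc E' \rtimes W$, and similarly for the smooth algebras.

\emph{Step 3. We pass to a covering.}
The torus $Y = \Hom (\Z [W]^r ,\C^\times) = (\C^\times)^N$ comes with an isogeny onto
$X \times X'$. Let $\Gamma$ be its kernel, and let $H$ be the group of all lifts to $Y$ of the
transformations of $X \times X'$ given by $W$. Then $H / \Gamma = W$ and
$H \subset (S^1)^N \rtimes S_N$. Put $\mc E'' = M_n (\mc O (Y))$, with the action of $H$ given by the
pullbacks of the $u_w$. The idempotent $p_\Gamma = |\Gamma|^{-1} \sum_{\gamma \in \Gamma} \gamma$ satisfies
\[
p_\Gamma (\mc E'' \rtimes H) p_\Gamma \cong (\mc E'')^\Gamma \rtimes W = \mc E' \rtimes W \,.
\]
It generates $\mc E'' \rtimes H$ as an ideal, because $\Gamma$ acts freely on $Y$. The same holds for
the smooth algebras. By Lemma \ref{lem:morita}.c we may replace $\mc E' \rtimes W$ by
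$\mc E'' \rtimes H$.

\emph{Step 4. We remove the matrices $u_w$.}
We have $u_w (u_{w'} \circ w^{-1}) = \lambda (w,w') u_{ww'}$ for a 2-cocycle $\lambda$ with values
in $\mc O (X)^\times$. Its image in $\mc O (Y)^\times / \C^\times = \Z [W]^r$ is a coboundary, as
$H^2 (W ,\Z [W]^r) = 0$. After multiplying the $u_w$ by characters of $Y$, we therefore obtain
matrices $u_h \; (h \in H)$ whose cocycle has values in $\C^\times$. That cocycle becomes a
coboundary on a Schur cover $\tilde H$ of $H$. Rescaling once more, we achieve
$u_h (u_{h'} \circ h^{-1}) = u_{hh'}$ for all $h,h' \in \tilde H$. Now $\mc E'' \rtimes H$ is a direct
summand of $\mc E'' \rtimes \tilde H$, and $f h \mapsto f u_h h$ is an isomorphism
\[
\mc E'' \rtimes \tilde H \isom M_n (\mc O (Y) \rtimes \tilde H) \,.
\]
Both statements hold for the smooth algebras too. So we have arrived at the inclusion
$\mc O (Y) \rtimes \tilde H \to C^\infty (Y_u) \rtimes \tilde H$, to which Theorem
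\ref{thm:monomial} applies.

The four steps use only homomorphisms, direct summands and Lemma \ref{lem:morita}, so they can be
applied to a countable direct sum, summand by summand. Moreover $Y$ and $\tilde H$ depend only on $X$
and $W$. For a direct sum we thus end with Theorem \ref{thm:monomial}, with $C$ a direct sum of
copies of $\C. \qquad \Box$

\chapter{Standard modules and the asymptotic Hecke algebra}

\section{Convolution algebras}

We collect the results from representation theory that we need. References are
\cite{BeDe,Ren,Wal}.

Fix a maximal split torus $A_0$ of $G$ and a minimal parabolic subgroup containing it. Let $W_0$ be
the Weyl group, and give $\mf a_0^* = X^* (A_0) \otimes \mh R$ a $W_0$-invariant inner product. Our Levi
subgroups $M$ contain $A_0$. We write $A_M$ for the split part of the center of $M$, and we regard
$\mf a_M^* = X^* (A_M) \otimes \mh R$ as a subspace of $\mf a_0^*$. Every $\nu \in \mf a_M^*$ defines a
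positive unramified character $\chi_\nu$ of $M$, with $\chi_\nu (m) = |\nu (m)|$ for algebraic
characters $\nu$ of $M$. If $\sigma$ is a character of $A_M$ or an irreducible $M$-representation, then
$\re \sigma \in \mf a_M^*$ is determined by the condition that $A_M$ acts on
$\sigma \otimes \chi_{- \re \sigma}$ by a unitary character.

Normalized parabolic induction and Jacquet restriction are denoted by $I_P^G$ and $r_P$. Both are exact
and preserve finite length. By second adjointness, $I_P^G$ is left adjoint to $r_{\bar P}$, where
$\bar P$ is opposite to $P$. The exponents of an $M$-representation of finite length are the
generalized eigencharacters of $A_M$.

A representation $\tau$ of finite length is tempered if and only if, for every $P$, the real parts of
the exponents of $r_P (\tau)$ are nonnegative combinations of roots in the unipotent radical of $P$
\cite[Proposition III.2.2]{Wal}. In particular this depends only on the irreducible constituents of
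$\tau$. If $\tau$ is tempered, then it extends continuously to the Schwartz algebra
\cite[\S III.7]{Wal}, and the summand $r_P^w (\tau)$ of $r_P (\tau)$ with unitary exponents is tempered
\cite[Lemme III.3.1]{Wal}.
\\[1mm]

The algebras $\mc H (G)$ and $\mc S (G)$ are direct sums of ideals $\mc H (G)^{\mf s}$ and
$\mc S (G)^{\mf s}$, indexed by the Bernstein components $\mf s$. For a compact open subgroup $K$, the
corresponding idempotent $e_K$ has finitely many nonzero components $e_K^{\mf s}$. For every $\mf s$ there
is a compact open subgroup $K_{\mf s}$, which we take inside a special maximal compact subgroup, such that
\[
\mc H (G)^{\mf s} = \mc H (G) e_K^{\mf s} \mc H (G) \qquad \text{for all } K \subset K_{\mf s} \,.
\]
For the rest of this chapter we fix $\mf s$ and $K \subset K_{\mf s}$, and we abbreviate
\[
\mc H = \mc H (G,K)^{\mf s} = e_K^{\mf s} \mc H (G) e_K^{\mf s} \,, \qquad
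\mc S = \mc S (G,K)^{\mf s} = e_K^{\mf s} \mc S (G) e_K^{\mf s} \,.
\]
The functor $\pi \mapsto \pi^K$ identifies the block $\mr{Rep}(G)^{\mf s}$ with the category of
$\mc H$-modules. The algebra $\mc H$ is a finite module over its center $Z$, and $Z$ is finitely generated.
The maximal ideals $z$ of $Z$ are the conjugacy classes of cuspidal pairs $(M,\sigma)$ in $\mf s$
\cite{BeDe}. We put $\norm{z} = \norm{\re \sigma}$.
\\[1mm]

Let $\delta$ be an irreducible unitary square-integrable representation of a Levi subgroup $M$. The class
$\mf d = [M,\delta]$, up to conjugation and unitary unramified twists, is called a Harish-Chandra
component. Only finitely many $\mf d$ induce to $\mr{Rep}(G)^{\mf s}$
\cite[Th\'eor\`eme VIII.1.2]{Wal}, and we consider only those. Let $X = \xnr (M)$ be the torus of
unramified characters. Let $W$ be the finite group of transformations
\begin{equation}\label{eq:W}
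\chi \mapsto \chi_w \, \dot w (\chi) \,, \qquad
\dot w \in N_G (M)/M ,\; \chi_w \in X_u ,\; \dot w \delta \cong \delta \otimes \chi_w \,.
\end{equation}
Its orbits are the conjugacy classes of the pairs $(M,\delta \otimes \chi)$.

Following \cite[\S 2.3]{Sol1}, we let $c (\mf d)$ be the norm of the real part of the cuspidal support of
$\delta$. That real part is orthogonal to $\mf a_M^*$. Hence the cuspidal support $z$ of
$I_P^G (\delta \otimes \chi)$ satisfies
\begin{equation}\label{eq:pyth}
\norm{z}^2 = c (\mf d)^2 + \norm{\re \chi}^2 .
\end{equation}

For a parabolic subgroup $P$ with Levi factor $M$, we form the universal family
$I_P^G (\delta \otimes \mc O (X))$. Its $K$-invariants are a free $\mc O (X)$-module $V_P$ of finite
rank. The center $Z$ acts on it through a finite homomorphism $Z \to \mc O (X)^W$. We will use the
following properties of these families.
\begin{itemize}
\item The family is generically irreducible \cite[Proposition IV.2.2]{Wal}.
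\item For two choices $P$ and $P'$ there is a nonzero rational intertwining operator $J_{P'|P}$ between
the families. It is compatible with induction in stages \cite[\S IV.1]{Wal}.
\item At every point of $X_u$, some rational multiple of $J_{P'|P}$ is regular and invertible.
This restates \cite[Lemme V.3.1]{Wal}, according to which conjugation by $J_{P'|P}$ is regular and
unitary on $X_u$.
\end{itemize}
By the first two properties, the algebras $\End_{\C (X)} (\C (X) \otimes_{\mc O (X)} V_P)$ are all one and the
same quotient $\mc Q$ of $\C (X) \otimes \mc H$. The action of $W$ on $\C (X)$ induces an action on $\mc Q$
that fixes the image of $\mc H$. In $\mc Q$ we have the subalgebras $\mc E_P = \End_{\mc O (X)} (V_P)$, and
left translation by $\dot w$ shows that $w (\mc E_P) = \mc E_{\dot w P}$. By the third property the
localization $\mc E_{P,\chi}$ at a point $\chi \in X_u$ does not depend on $P$. Hence neither does
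$\mc E^\infty = C^\infty (X_u) \otimes_{\mc O (X)} \mc E_P$, and $W$ acts on this algebra. We write
$\mc S_{\mf d} = (\mc E^\infty)^W$.

\begin{thm}\label{thm:plancherel} \textup{\cite{Wal}, see also \cite[\S 2.2]{Sol1}}\\
The Fourier transform is an isomorphism of Fr\'echet algebras
$\mc S \to \bigoplus_{\mf d} \mc S_{\mf d}$.
\end{thm}

\section{The asymptotic Hecke algebra}

Let $\Sigma (P)$ be the set of reduced roots of $A_M$ in $P$. We call $\chi \in X$ dominant for $P$ if
$\inp{\re \chi}{\alpha} \geq 0$ for all $\alpha \in \Sigma (P)$. Define
\[
\mc E = \{ x \in \mc Q : x \in \mc E_{P,\chi} \text{ whenever $\chi$ is dominant for } P \} \,.
\]
This algebra is stable under $W$ and contains the image of $\mc H$. We put
\[
\mc J_{\mf d} = \mc E^W \,, \qquad \mc J = \mc J (G,K)^{\mf s} = \bigoplus\nolimits_{\mf d} \mc J_{\mf d} \,.
\]
By Theorem \ref{thm:plancherel} we have $\mc H \subset \mc J \subset \mc S$. The union over $K$ of these
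algebras, summed over $\mf s$, is the algebra $\mc J (G)$ of \cite{BrKa}, see also \cite{Suz,Daw2}. It
consists of the Schwartz functions whose Fourier transforms are rational, without poles at dominant
characters. The opposite sign convention yields the image of $\mc J (G)$ under the involution
$f^* (g) = \overline{f (g^{-1})}$, and our results carry over to that algebra.

The definition refers to real inequalities, but it describes an algebraic object. For the Iwahori block
a related observation is made in \cite{Daw1}.

\begin{prop}\label{prop:glue}
\begin{description}
\item[a)] If $\chi$ is dominant for $P$, then $\mc E_\chi = \mc E_{P,\chi}$. In particular
$\mc E^\infty = C^\infty (X_u) \otimes_{\mc O (X)} \mc E$.
\item[b)] There is an isomorphism $\mc E \cong M_n (\mc O (X))$ under which $W$ acts as in \eqref{eq:action}.
\end{description}
\end{prop}
\emph{Proof.}
a) Let $P$ and $P'$ be adjacent, and separated by the root $\alpha$. Let $M_\alpha \supset M$ be the
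corresponding Levi subgroup, and let $X_\alpha \subset X$ be the image of $\xnr (M_\alpha)$, a subtorus of
codimension one. The operator $J_{P'|P}$ is induced from $M_\alpha$, so in the compact picture it is
invariant under translation by $X_\alpha$. Hence the proper closed subset
$\{ \chi : \mc E_{P,\chi} \neq \mc E_{P',\chi} \}$ is a finite union of cosets of $X_\alpha$. The function
$\inp{\re \chi}{\alpha}$ is constant on each of them. The constants are nonzero, because these cosets do not
meet $X_u$.

Let $Y_\alpha$ be the union of those cosets, for all adjacent pairs separated by $\pm \alpha$, on which
$\inp{\re \chi}{\alpha} < 0$. Consider the Zariski-open sets
\[
U_P = X \setminus \bigcup\nolimits_{\alpha \in \Sigma (P)} Y_\alpha \,.
\]
The set $U_P$ contains every character that is dominant for $P$, so the $U_P$ cover $X$. Suppose that
$\chi \in U_P \cap U_{P'}$, where now $P$ and $P'$ are arbitrary. A minimal gallery from $P$ to $P'$ only crosses
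walls of roots $\alpha \in \Sigma (P) \cap - \Sigma (P')$, and for those $\chi \notin Y_\alpha \cup Y_{-\alpha}$.
Therefore $\mc E_{P,\chi} = \mc E_{P',\chi}$. Thus the sheaves $\mc E_P |_{U_P}$ glue to a coherent sheaf of
subalgebras of $\mc Q$. Its global sections are $\mc E$, and a) follows because $X$ is affine.\\
b) Let $V$ be the reflexive hull of the lattice $\mc E V_P \subset \C (X) \otimes_{\mc O (X)} V_P$. It is stable
under $\mc E$, which is locally a matrix algebra by a). So locally $V$ is a direct sum of $n$ copies of one
reflexive fractional ideal. Such ideals are principal, since $\mc O (X)$ is factorial. Hence $V$ is projective and
$\mc E = \End_{\mc O (X)} (V)$. Finitely generated projective modules over a Laurent polynomial ring over a field are
free \cite{Swa}, so $\mc E \cong M_n (\mc O (X))$. Finally, every $\mc O (X)$-linear automorphism of this algebra is
inner, because $\mr{Pic}(X) = 0. \qquad \Box$
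\\[2mm]

In particular $\mc J$ is a finite $Z$-module, and $\mc J_{\mf d} \to \mc S_{\mf d}$ is an inclusion of the form
\eqref{eq:0.3}.

\section{The Langlands classification}

For a dominant $\nu \in \mf a_0^*$, let $Q_\nu$ be the standard parabolic subgroup whose Levi factor $L_\nu$ has
the roots orthogonal to $\nu$. Let $\mc T_\nu$ be the category of tempered $L_\nu$-representations of finite
length, and write
\[
I_\nu (\tau) = I_{Q_\nu}^G (\tau \otimes \chi_\nu) \,.
\]
The Langlands classification \cite{Kon,Ren} says that $I_\nu (\tau)$ has a unique irreducible quotient if
$\tau \in \mc T_\nu$ is irreducible, and that every irreducible $\pi$ arises in this way from a unique
$\nu = \nu (\pi)$ and $\tau$. Moreover $\pi$ embeds in $I_{\bar Q_\nu}^G (\tau \otimes \chi_\nu)$. Hence the
Hermitian dual $\pi^h$ is a quotient of $I_{\bar Q_\nu}^G (\tau \otimes \chi_{-\nu})$, and
\begin{equation}\label{eq:dual}
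\norm{\nu (\pi^h)} = \norm{\nu (\pi)} \,.
\end{equation}

For $\pi$ of finite length, let $R_\nu (\pi)$ be the summand of $r_{\bar Q_\nu}(\pi) \otimes \chi_\nu^{-1}$ with
unitary exponents. The functor $R_\nu$ is exact. It is right adjoint to $I_\nu$, regarded as a functor on
representations of finite length with unitary exponents. The following computation underlies the Langlands
classification, compare \cite[\S XI.2]{BoWa}.

\begin{lem}\label{lem:exponents}
Suppose that $\norm{\nu'} \leq \norm{\nu}$ and $\tau \in \mc T_{\nu'}$. If $\nu' \neq \nu$, then
$R_\nu I_{\nu'} (\tau) = 0$. If $\nu' = \nu$, then the unit $\tau \to R_\nu I_\nu (\tau)$ is an isomorphism.
\end{lem}
\emph{Proof.}
Write $Q,L,Q',L'$ for the groups attached to $\nu$ and $\nu'$. By the geometric lemma,
$r_{\bar Q} I_{\nu'}(\tau)$ has a filtration indexed by $w \in W_L \backslash W_0 / W_{L'}$, with subquotients
\[
I^L_{L \cap w Q' w^{-1}} \big( w \cdot r_{L' \cap w^{-1} \bar Q w} (\tau \otimes \chi_{\nu'}) \big) \,.
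\]
The real part of an exponent of this subquotient is the projection to $\mf a_L^*$ of $w (\nu' + \mu)$, where
$\mu$ is the real part of an exponent of $r_{L' \cap w^{-1} \bar Q w}(\tau)$. Since $\tau$ is tempered, $\mu$ is
a nonnegative combination of roots that pair negatively with $w^{-1} \nu$. If the projection equals $\nu$, then
\[
\norm{\nu}^2 = \inp{w \nu'}{\nu} + \inp{\mu}{w^{-1} \nu} \leq \inp{w \nu'}{\nu} \leq \norm{\nu'} \norm{\nu} \,.
\]
This forces $w \nu' = \nu$. Both elements are dominant, so $\nu' = \nu$ and $w \in W_L$. The subquotient for
$w \in W_L$ is $\tau \otimes \chi_\nu$. That proves the first claim, and it shows that $R_\nu I_\nu (\tau)$ has the
same length as $\tau$. The unit is injective because $I_\nu$ is faithful, so it is bijective. $\qquad \Box$
\\[2mm]

Let $\mc C_{\leq r}$ be the category of $G$-representations of finite length all of whose irreducible constituents
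satisfy $\norm{\nu (\pi)} \leq r$. We define $\mc C_{<r}$ similarly. In the next lemma $\nu$ runs over the dominant
elements of norm $r$.

\begin{lem}\label{lem:standard}
\begin{description}
\item[a)] If $0 \neq \tau \in \mc T_\nu$, then $I_\nu (\tau)$ lies in $\mc C_{\leq r}$ but not in $\mc C_{<r}$.
\item[b)] Suppose that $\pi \in \mc C_{\leq r}$ has no nonzero quotient in $\mc C_{<r}$. Then
$R_\nu (\pi) \in \mc T_\nu$, and the counit $\bigoplus_\nu I_\nu R_\nu (\pi) \to \pi$ is surjective.
\item[c)] If moreover $\pi$ is a subrepresentation of $\bigoplus_\nu I_\nu (\tau_\nu)$ with
$\tau_\nu \in \mc T_\nu$, then $\pi = \bigoplus_\nu I_\nu (\tau'_\nu)$ for certain subrepresentations
$\tau'_\nu \subset \tau_\nu$.
\end{description}
\end{lem}
\emph{Proof.}
Let $\pi'$ be the Langlands quotient of $I_{\nu'}(\tau')$. By adjunction $R_{\nu'}(\pi') \neq 0$, so Lemma
\ref{lem:exponents} gives $R_{\nu'}(\pi') \cong \tau'$. It also gives $R_{\nu''}(\pi') = 0$ for every
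$\nu'' \neq \nu'$ with $\norm{\nu''} \geq \norm{\nu'}$.\\
a) If $\pi'$ is a constituent of $I_\nu (\tau)$, then $R_{\nu'} I_\nu (\tau) \neq 0$, so $\norm{\nu'} \leq r$. The
Langlands quotients that occur have $\nu' = \nu$.\\
b) By the above, all constituents of $R_\nu (\pi)$ are tempered. The counit becomes surjective after applying any
$R_\nu$. So its cokernel is killed by all these functors, lies in $\mc C_{<r}$ and therefore vanishes.\\
c) By Lemma \ref{lem:exponents} we can identify $\tau'_\nu := R_\nu (\pi)$ with a subrepresentation of $\tau_\nu$.
The counit is natural, so its image is $\bigoplus_\nu I_\nu (\tau'_\nu)$. Now use b). $\qquad \Box$

\section{Finite dimensional modules}

Let $\mc T_\nu^{\mf s} \subset \mc T_\nu$ consist of the $\tau$ with $I_\nu (\tau) \in \mr{Rep}(G)^{\mf s}$. We write
$\Modf$ for categories of finite dimensional modules. On the level of simple objects, part a) below is the
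classification in \cite{Suz}.

\begin{prop}\label{prop:local}
\begin{description}
\item[a)] There is an equivalence of categories
$\Phi : \bigoplus_\nu \mc T_\nu^{\mf s} \to \Modf (\mc J)$ such that the restriction of $\Phi (\tau)$ to $\mc H$ is
naturally isomorphic to $I_\nu (\tau)^K$. If $\tau \in \mc T_\nu^{\mf s}$ is irreducible and $\Phi (\tau)$ is a
$\mc J_{\mf d}$-module with $Z$-character $z$, then $\norm{\nu}^2 = \norm{z}^2 - c (\mf d)^2$.
\item[b)] For every $\mf d$, the algebra $\mc E$ is projective as a left $\mc J_{\mf d}$-module.
\end{description}
\end{prop}
\emph{Proof.}
a) The category $\Modf (\mc J)$ decomposes over the points $\xi$ of the varieties $X/W$. Each $\xi$ is represented by
a pair $(M,\delta \otimes \chi_\nu)$ with $\delta$ unitary, $\nu$ dominant and $M \subset L := L_\nu$ standard. Here
$\nu$ is unique. An element of $G$ that conjugates one such representative to another normalizes $Q_\nu$ and $L$, so
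it lies in $L$. Thus $\xi$ amounts to $\nu$ together with the $L$-conjugacy class $\eta$ of $(M,\delta)$.

Take this $\delta$ as the base point of $\mf d$, and let $P \subset Q_\nu$ be standard with Levi factor $M$. By
\eqref{eq:W} the stabilizer of $\chi_\nu$ in $W$ is
\[
W_\xi = \{ w \in N_L (M)/M : w \delta \cong \delta \} \,.
\]
This is also the stabilizer of $1 \in X$ in the analogous group for $L$. Let $\hO$ be the completed local ring of $X$ at
$1$, with maximal ideal $\mf m$. Translation identifies it $W_\xi$-equivariantly with the completed local ring at
$\chi_\nu$. Put
\[
\Pi = I_{P \cap L}^L (\delta \otimes \hO) \,, \qquad \widehat V = I_\nu (\Pi)^K .
\]
Then $\widehat V$ is the completion of $V_P$ at $\chi_\nu$.

The intertwining operators for $L$ can be made regular and invertible at the unitary point $1$. So for
$w \in W_\xi$ there is a $w$-semilinear $L$-automorphism $T_w$ of $\Pi$. By generic irreducibility it is unique up to
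$\hO^\times$. Hence $D = \bigoplus_w \hO \, T_w$ is a twisted crossed product of $\hO$ and $W_\xi$. It acts on
$\widehat V$, and on $\Pi^{K'}$ for every compact open $K' \subset L$. These modules are free of finite rank over $\hO$, so
they are projective over $D$, by averaging over $W_\xi$. Conjugation by $T_w$ is semilinear and fixes the image of the Hecke
algebra, so it is the action of $w$ defined earlier. As $\chi_\nu$ is dominant for $P$, Proposition
\ref{prop:glue}.a shows that the completion of $\mc J$ at $\xi$ is
\[
\hJ_\xi = \End_{\hO} (\widehat V)^{W_\xi} = \End_D (\widehat V) \,.
\]

Next we apply Theorem \ref{thm:plancherel} to $L$, with $K'$ small enough. The center of the Schwartz algebra of $L$
decomposes $\mc T_\nu$ into subcategories $\mc T_\eta$. A matrix coefficient of an object of $\mc T_\eta$ defines a
distribution with finite support on $X_u$, which has finite order. So the Schwartz algebra acts on the $K'$-invariants through
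a finite dimensional quotient of $\End_D (\Pi^{K'})$. The Hecke algebra of $L$ is dense, so it surjects onto all
those quotients. It follows that $\tau \mapsto \tau^{K'}$ is an equivalence
\begin{equation}\label{eq:tempered}
\mc T_\eta \cong \Modf \big( \End_D (\Pi^{K'}) \big) \,.
\end{equation}

Let $N$ be a finitely generated projective $D$-module. Then $Y \mapsto Y \otimes_D N$ identifies $\Modf (\End_D (N))$ with the
quotient of $\Modf (D^{\mr{op}})$ by the Serre subcategory of the $Y$ with $Y \otimes_D N = 0$. Indeed, up to Morita
equivalence this functor is multiplication by an idempotent. We apply this to $N = \Pi^{K'}$ and to $N = \widehat V$. Since $I_\nu$ is
exact, there are natural isomorphisms of $\mc H$-modules
\[
Y \otimes_D \widehat V \cong I_\nu (Y \otimes_D \Pi)^K .
\]
As $I_\nu$ and taking $K$-invariants are faithful here, the two Serre subcategories coincide. We obtain an equivalence
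\[
\Phi : \mc T_\eta \to \Modf (\hJ_\xi) \,, \qquad \Phi (Y \otimes_D \Pi) = Y \otimes_D \widehat V \,,
\]
which lifts $\tau \mapsto I_\nu (\tau)^K$. Summing over $\xi$ gives the first claim, and the second is \eqref{eq:pyth}.\\
b) Projectivity can be checked after completion at every $\xi$. As a left $\hJ_\xi$-module, the completion of $\mc E$ is a
direct sum of copies of $\End_{\hO}(\widehat V)$, and hence of copies of $\widehat V$. We have
$\widehat V / \mf m^k \widehat V = \Phi (\Pi / \mf m^k \Pi)$. For $\tau \in \mc T_\eta$, second adjointness gives
\begin{align*}
\Hom_{\hJ_\xi} (\widehat V ,\Phi (\tau)) & = \varinjlim\nolimits_k \Hom_L (\Pi / \mf m^k \Pi ,\tau) \\
& = \varinjlim\nolimits_k \Hom_M \big( \delta \otimes \hO / \mf m^k , r^w_{\bar P \cap L}(\tau) \big) \,.
\end{align*}
Now use \eqref{eq:tempered} for the group $M$, for which $D = \hO$. It identifies the part of the tempered category of $M$ that
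belongs to $\delta$ with $\Modf (\hO)$, and $\delta \otimes \hO / \mf m^k$ with $\hO / \mf m^k$. The functor
$\varinjlim_k \Hom (\hO / \mf m^k ,?)$ is exact on $\Modf (\hO)$. So $\Hom_{\hJ_\xi}(\widehat V ,?)$ is exact on finite
dimensional modules. Consequently a projective cover of $\widehat V$ is an isomorphism modulo every power of the maximal ideal of
$\hO^{W_\xi}$, and is therefore an isomorphism. $\qquad \Box$

\section{The filtration of a Bernstein block}

Let $c_1 > \cdots > c_d$ be the values of $c (\mf d)$ on the Harish-Chandra components in $\mf s$. We define
\[
\mc J_i = \bigoplus\nolimits_{c (\mf d) = c_i} \mc J_{\mf d} \,, \qquad
\mc H_i = \ker (\mc H \to \mc J_1 \oplus \cdots \oplus \mc J_i) \,.
\]
Then $\mc H = \mc H_0 \supset \cdots \supset \mc H_d = 0$, and $\mc H_{i-1} / \mc H_i$ embeds in $\mc J_i$. This is the
filtration of \cite[\S 2.4]{Sol1}, with the components of equal $c (\mf d)$ taken together.

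\begin{thm}\label{thm:ideal}
The subalgebra $\mc I = \mc H_{i-1} / \mc H_i$ of $\mc J_i$ satisfies $\mc J_i \, \mc I = \mc I$ and
$\mc I \mc J_i = \mc J_i$.
\end{thm}
\emph{Proof.}
These are statements about finite $Z$-modules, so we may complete at a maximal ideal $z$. We indicate completion by a hat.
By Proposition \ref{prop:local}.a, every simple $\hH$-module $\pi^K$ satisfies $\norm{\nu (\pi)}^2 = \norm{z}^2 - c_j^2$ for a
unique $j$, which we call its level. Since $\hH$ is finite over a complete local ring, there are orthogonal idempotents
$e_1 ,\ldots ,e_d \in \hH$ with sum $1$, such that $e_j$ acts as $1$ on the simple modules of level $j$ and as $0$ on the others.

Fix $i$, let $\phi : \hH \to \hJ_i$ be the natural map, and put
\[
e = e_i \,, \qquad f = e_{i+1} + \cdots + e_d \,, \qquad B = \hH / \hH f \hH \,.
\]
If $\norm{z} < c_i$, then $e = 0$ and $\hJ_i = 0$, and the four steps below are trivial. Otherwise put
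$r = (\norm{z}^2 - c_i^2)^{1/2}$. A finite dimensional $\hH$-module belongs to $\mc C_{\leq r}$ if and only if $f$ kills it, and
to $\mc C_{<r}$ if and only if $e + f$ kills it. The finite dimensional $\hJ_i$-modules are the modules
$\bigoplus_{\norm{\nu} = r} \Phi (\tau_\nu)$ that are supported at $z$. By Lemma \ref{lem:standard}.a they are killed by $f$, and no
nonzero one is killed by $e$. Hence $\phi$ factors through $B$, and
\begin{equation}\label{eq:full}
\hJ_i \, \phi (e) \hJ_i = \hJ_i \,.
\end{equation}

\emph{Step 1. $\phi (Be) = \hJ_i \phi (e)$.}
The image of $Be$ in $\hJ_i / z^m \hJ_i$ is generated as an $\hH$-module by a vector fixed by $e$. So it has no nonzero
quotient in $\mc C_{<r}$. By Lemma \ref{lem:standard}.c and Proposition \ref{prop:local}.a it is a $\hJ_i$-submodule. Thus
$\hJ_i \phi (e) \subset \phi (Be) + z^m \hJ_i$ for all $m$, and Krull's intersection theorem gives the claim.

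\emph{Step 2. $\phi$ is injective on $Be$.}
The module $Be / z^m Be$ lies in $\mc C_{\leq r}$ and has no nonzero quotient in $\mc C_{<r}$. By Lemma \ref{lem:standard}.b and
Proposition \ref{prop:local}.a it is an $\hH$-module quotient of a $\hJ_i$-module, so $\ker \phi$ annihilates it. This holds for all
$m$, whence
\begin{equation}\label{eq:left}
(\ker \phi) \, e \subset \hH f \hH \,.
\end{equation}

\emph{Step 3. $\phi$ is injective on $eB$.}
The kernel of $\mc H \to \mc J_i$ is the annihilator of a collection of unitary representations, because $X_u$ is Zariski-dense
in $X$. So it is stable under the involution $*$. This involution gives a conjugate-linear anti-isomorphism from the completion of
$\mc H$ at $z$ to that at the Hermitian dual point $z^h$. We have $\norm{z^h} = \norm{z}$. By \eqref{eq:dual}, the $e_j^*$ are a
possible choice of idempotents at $z^h$. Applying $*$ to \eqref{eq:left} at $z^h$, we find $e \, (\ker \phi) \subset \hH f \hH$ at $z$.

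\emph{Step 4. $\phi$ is injective on $BeB$.}
By \eqref{eq:full} and Step 1, we can write $1 = \sum_k \phi (a_k) b_k$ with $a_k \in Be$ and $b_k \in \phi (e) \hJ_i$. Let
$y \in Be$. By Steps 1 and 2 there are $y_k \in eBe$ with $\phi (y_k) = b_k \phi (y)$, and $y = \sum_k a_k y_k$. Multiplying on the
right by elements of $eB$ and summing, we see that every $x \in BeB$ has the form
\[
x = \sum\nolimits_k a_k x_k \qquad \text{with } x_k \in eB ,\; \phi (x_k) = b_k \phi (x) \,.
\]
If $\phi (x) = 0$, then all $x_k$ vanish by Step 3, so $x = 0$.

Now we show by induction that $\hH_i = \hH f \hH$. For $i = 0$ we have $f = 1$ and there is nothing to prove. Assume that
$\hH_{i-1} = \hH (e+f) \hH$. Then $\hH_{i-1} / \hH f \hH = BeB$, and $\hH_i / \hH f \hH$ is the kernel of $\phi$ on this ideal. It
vanishes by Step 4.

Consequently the completion of $\mc I$ is $\phi (BeB) = \hJ_i \phi (e) \phi (B)$, by Step 1. This is a left ideal of $\hJ_i$. By
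\eqref{eq:full} it generates $\hJ_i$ as a right ideal. $\qquad \Box$

\chapter{Homological invariants of reductive $p$-adic groups}

\section{Bivariant $K$-theory}

We give $\mc H (G)$ and $\mc J (G)$ the fine bornology. A subset of $\mc S (G)$ is bounded if it is a bounded subset of one of
the nuclear Fr\'echet algebras $\mc S (G,K)$. This is the setting of \eqref{eq:0.1}.

A general homology theory need not commute with infinite direct sums. To treat all Bernstein components at once, we therefore
need some uniformity. For a single component the next lemma is superfluous.

\begin{lem}\label{lem:uniform}
\begin{description}
\item[a)] Representatives $(M,\delta)$ of all Harish-Chandra components of $G$ can be chosen such that only finitely many pairs
$(X,W)$ occur.
\item[b)] The number of Harish-Chandra components in a Bernstein component $\mf s$ is bounded independently of $\mf s$.
\end{description}
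\end{lem}
\emph{Proof.}
a) There are finitely many $M$ and finitely many groups $N_G (M)/M$. The translations in $W$ are characters that are trivial on
$A_M$, and those form a finite group. So $|W|$ is bounded. The map $w \mapsto \chi_w$ is a 1-cocycle with values in the divisible
group $X_u$, and its class is killed by $|W|$. Twisting $\delta$ by an element of $X_u$ changes it by an arbitrary coboundary. We can
thus achieve $\chi_w^{|W|} = 1$ for all $w$, which leaves finitely many possibilities.\\
b) Let $(X,W)$ belong to a unitary supercuspidal pair in $\mf s$. By \cite[Theorem F]{Sol2}, $HP_0 (\mc S (G)^{\mf s})$ is isomorphic to
the space of $W$-invariants, for a certain twisted action, in
$\bigoplus_{w \in W} H_{dR}^{\mr{even}} (X^w)$. By a) its dimension is bounded. On the other hand, the units of the algebras
$\mc S_{\mf d}$ define linearly independent classes in $HP_0 (\mc S (G)^{\mf s})$, since they are separated by the traces of tempered
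representations. $\qquad \Box$

\begin{thm}\label{thm:main}
The inclusions
\[
\mc H (G) \to \mc J (G) \to \mc S (G)
\]
are $kk$-equivalences. So are $\mc H (G)^{\mf s} \to \mc J (G)^{\mf s} \to \mc S (G)^{\mf s}$ for every Bernstein component $\mf s$,
and $\mc H (G,K)^{\mf s} \to \mc J (G,K)^{\mf s} \to \mc S (G,K)^{\mf s}$ for every $K \subset K_{\mf s}$.
\end{thm}
\emph{Proof.}
Choose a subgroup $K \subset K_{\mf s}$ for each $\mf s$, and write $e_{\mf s} = e_K^{\mf s}$. Let $B$ be one of the three algebras, and
put $B_0 = \bigoplus_{\mf s} e_{\mf s} B e_{\mf s}$. We first show that $B_0 \to B$ is a $kk$-equivalence. Let
$K_1 \supset K_2 \supset \cdots$ be a neighborhood basis of $1$ consisting of compact open subgroups, and consider the orthogonal
idempotents
\[
f_{1,\mf s} = e_{K_1}^{\mf s} \,, \qquad f_{m,\mf s} = e_{K_m}^{\mf s} - e_{K_{m-1}}^{\mf s} \quad (m > 1) \,.
\]
Each of them is a finite sum $\sum a_k b_k$ with $a_k \in f_{m,\mf s} \mc H (G) e_{\mf s}$ and
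$b_k \in e_{\mf s} \mc H (G) f_{m,\mf s}$. A bounded subset of $B$ is annihilated on both sides by almost all $f_{m,\mf s}$, and the
sum of the others acts on it as the identity. So all these $a_k$ and $b_k$ together satisfy the hypotheses of Lemma
\ref{lem:morita}.c.

Next we consider $\bigoplus_{\mf s} \mc H (G,K)^{\mf s} \to \bigoplus_{\mf s} \mc J (G,K)^{\mf s}$. Filter the $\mf s$-summand on the left by
the ideals $\mc H_i$, and that on the right by the ideals $\bigoplus_{j>i} \mc J_j$. By Lemma \ref{lem:uniform}.b the direct sums of these
filtrations have finite length. They are admissible, because the bornologies are fine. The induced map on the $i$-th subquotients is the
direct sum over $\mf s$ of the inclusions $\mc H_{i-1} / \mc H_i \to \mc J_i$. It is a $kk$-equivalence by Theorem \ref{thm:ideal} and Lemma
\ref{lem:morita}.c. The five lemma shows that $\mc H (G) \to \mc J (G)$ is a $kk$-equivalence.

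By Theorem \ref{thm:plancherel}, the remaining map is the direct sum of the inclusions $\mc J_{\mf d} \to \mc S_{\mf d}$ over all
Harish-Chandra components. Propositions \ref{prop:glue} and \ref{prop:local}.b say that each of them satisfies the hypotheses of Theorem
\ref{thm:torus}. By Lemma \ref{lem:uniform}.a they fall into finitely many families with a fixed $(X,W)$. So Theorem \ref{thm:torus} applies to
their direct sum.

The same proof, with one $\mf s$ instead of all, gives the other statements. $\qquad \Box$

\begin{cor}\label{cor:main}
\begin{description}
\item[a)] For every complete bornological algebra $C$, the inclusion induces an isomorphism
\[
HP_* (\mc H (G) \hot C) \to HP_* (\mc S (G) \hot C) \,.
\]
The same holds for periodic cyclic cohomology, and for analytic and local cyclic homology.
\item[b)] Let $K_*^{\mr{top}}$ be any homology theory that agrees with topological $K$-theory on the Fr\'echet algebras
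$\mc S (G,K)^{\mf s}$, see \textup{\cite{CuTh,CMR}}. There are isomorphisms of abelian groups
\[
K_*^{\mr{top}} (\mc H (G)^{\mf s}) \cong K_* (C_r^* (G)^{\mf s}) \,.
\]
\end{description}
\end{cor}
\emph{Proof.}
Part a) is immediate. For b) we also use that $\mc S (G,K)^{\mf s}$ is dense and holomorphically closed in a full corner of
$C_r^* (G)^{\mf s}$, see \cite[\S 3.1]{Sol1}. $\qquad \Box$
\\[2mm]

The case $C = \C$ of part a) is \eqref{eq:0.1}. The groups on the right in part b) are those computed in \cite{Sol3,ClCr}.

\section{Hochschild homology and algebraic $K$-theory}

In this section we disregard bornologies. For a unital algebra $B$, let $\mr{per}(B)$ be the dg category of perfect complexes of right
$B$-modules. An \emph{additive invariant} is a functor $E$ from small dg categories over $\C$ to an additive category, which inverts Morita
equivalences and sends semiorthogonal decompositions to direct sums \cite[Chapter 2]{Tab}. We write $E(B) = E(\mr{per}(B))$. Examples are
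algebraic $K$-theory, Hochschild homology, topological Hochschild homology and all variants of cyclic homology.

\begin{thm}\label{thm:additive}
Let $\mc H = \mc H (G,K)^{\mf s}$ and $\mc J = \mc J (G,K)^{\mf s}$, with $K \subset K_{\mf s}$.
\begin{description}
\item[a)] $\mc H_{i-1} / \mc H_i$ is an idempotent ideal of $\mc H / \mc H_i$. It is finitely generated and projective as a right
$\mc H / \mc H_i$-module, with endomorphism algebra $\mc J_i$.
\item[b)] There is a semiorthogonal decomposition
$\mr{per}(\mc H) = \langle \mr{per}(\mc J_1) ,\ldots ,\mr{per}(\mc J_d) \rangle$.
\item[c)] The inclusion induces an isomorphism $E (\mc H) \to E (\mc J)$ for every additive invariant $E$.
\item[d)] The inclusion $\mc H (G) \to \mc J (G)$ induces isomorphisms on Hochschild homology, cyclic homology and algebraic $K$-theory, in
all degrees.
\end{description}
\end{thm}
\emph{Proof.}
a) Write $B = \mc H / \mc H_i$ and $\mc I = \mc H_{i-1} / \mc H_i$. By Theorem \ref{thm:ideal} we have
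$\mc I^2 = \mc I \mc J_i \mc I = \mc I$, and $1 = \sum_{k=1}^m a_k b_k$ with $a_k \in \mc I$ and $b_k \in \mc J_i$. The maps
$x \mapsto b_k x$ from $\mc I$ to $\mc I \subset B$ are right $B$-linear, and $x = \sum_k a_k (b_k x)$. Hence
$\mc I \cong \epsilon B^m$, where $\epsilon = (b_k a_l) \in M_m (\mc I)$ is idempotent. As $\mc I$ is a left ideal in both $B$ and $\mc J_i$,
\[
\epsilon M_m (B) \epsilon = \epsilon M_m (\mc I) \epsilon = \epsilon M_m (\mc J_i) \epsilon \,.
\]
Furthermore $\epsilon \mc J_i^m \cong \mc J_i$. So $? \otimes_B \mc J_i$ sends $\mc I$ to $\mc J_i$ and induces an isomorphism
$\End_B (\mc I) \cong \mc J_i$.\\
b) Let $\mc A$ and $\mc B$ be the thick subcategories of $\mr{per}(B)$ generated by $B / \mc I$ and $\mc I$, respectively. The exact sequence
$0 \to \mc I \to B \to B / \mc I \to 0$ shows that $B / \mc I$ is indeed perfect, and that $\mc A$ and $\mc B$ generate $\mr{per}(B)$. Since
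$\mc I$ is projective and idempotent,
\[
\mr{RHom}_B (\mc I , B / \mc I) = 0 \qquad \text{and} \qquad \mc I \otimes_B^{\mh L} B / \mc I = 0 \,.
\]
Thus $\mr{per}(B) = \langle \mc A ,\mc B \rangle$. It also follows that $\mr{RHom}_B (B / \mc I , B / \mc I)$ and
$B / \mc I \otimes_B^{\mh L} B / \mc I$ both equal $B / \mc I$. So $? \otimes_B^{\mh L} B / \mc I$ kills $\mc B$ and restricts to an equivalence
$\mc A \to \mr{per}(B / \mc I)$. By a), $? \otimes_B^{\mh L} \mc J_i$ restricts to an equivalence $\mc B \to \mr{per}(\mc J_i)$. As
$B / \mc I = \mc H / \mc H_{i-1}$, the claim follows by induction on $i$.\\
c) By the proof of b), the map
\[
E (\mc A) \oplus E (\mc B) = E (B) \to E (B / \mc I) \oplus E (\mc J_i)
\]
induced by $B \to B / \mc I \oplus \mc J_i$ is triangular, with isomorphisms on the diagonal. By induction
$E (\mc H / \mc H_i) \to \bigoplus_{j \leq i} E (\mc J_j)$ is an isomorphism. Take $i = d$.\\
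d) The inclusion $\mc H (G) \to \mc J (G)$ is a filtered colimit of finite direct sums of the inclusions in c), and these three theories commute
with filtered colimits. $\qquad \Box$
\\[2mm]

In particular, with the sum taken over all Harish-Chandra components of $G$,
\[
K_*^{\mr{alg}} (\mc H (G)) \cong \bigoplus\nolimits_{\mf d} K_*^{\mr{alg}} (\mc J_{\mf d}) \,.
\]
Part a) also describes the asymptotic Hecke algebra without reference to Schwartz functions or intertwining operators, once the ideals
$\mc H_i$ are given.

\section{Example: $SU_3$}
\label{sec:example}

Let $G$ be the quasi-split special unitary group in three variables for an unramified quadratic extension, and let $q$ be the cardinality of
the residue field of the base field. An Iwahori subgroup $K$ lies in two maximal compact subgroups $K_0$ and $K_1$, with index $q+1$ and
$q^3 + 1$. The algebra $\mc H = \mc H (G,K)$ is Morita equivalent to a Bernstein block. It is the affine Hecke algebra of type $\tilde A_1$ with
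parameters $q$ and $q^3$, so it is freely generated by the idempotents $p_0 = e_{K_0}$ and $p_1 = e_{K_1}$. The assignment
\[
p_0 \mapsto \matje{1}{0}{0}{0} \,, \qquad p_1 \mapsto \matje{t}{1}{t(1-t)}{1-t}
\]
identifies it with
\[
\big\{ \matje{a}{b}{c}{d} \in M_2 (\C [t]) : c(0) = c(1) = 0 \big\} \,.
\]
There are four one-dimensional modules, given by $a(0), d(0), a(1)$ and $d(1)$. Such a character is square-integrable if and only if
$\sum_w |\chi (T_w)|^2 / q_w$ converges, where $q_w = [KwK : K]$. This holds for the Steinberg character $d(1)$, and for $a(0)$, which sends the
standard generators $T_0$ and $T_1$ to $q$ and $-1$. The only other Harish-Chandra component is the unitary principal series.

The smallest nonzero ideal in the filtration is therefore
\[
\mc I = \big\{ \matje{a}{b}{c}{d} \in \mc H : a(0) = d(1) = 0 \big\} \,.
\]
Put $V = \C [t] \oplus (1-t) \C [t]$. Then $\mc I$ consists of the matrices with first column in $tV$ and second column in $V$. This is visibly a
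left ideal of $\End_{\C [t]}(V)$, which generates that algebra as a right ideal. By Theorem \ref{thm:additive}.a
\[
\mc J \cong \C \oplus \C \oplus \End_{\C [t]}(V) \cong \C \oplus \C \oplus M_2 (\C [t]) \,.
\]
Hence $E (\mc H) \cong E(\C)^2 \oplus E (\C [t])$ for every additive invariant, and both $\mc H$ and $\mc S (G,K)$ are $kk$-equivalent to $\C^3$.

Finally we look at the larger group $K_0$. We have $\mc H (G,K_0) = p_0 \mc H p_0 \cong \C [t]$, so $HP_0 (\mc H (G,K_0))$ has dimension one. But
both the square-integrable character $a(0)$ and the unitary principal series have $K_0$-fixed vectors. So $\mc S (G,K_0)$ has two nonzero direct
summands, whose units are separated by traces, and $HP_0 (\mc S (G,K_0))$ has dimension at least two. Thus the condition on $K$ in Theorem
\ref{thm:main} cannot be dropped, even for periodic cyclic homology.

\begin{thebibliography}{BoWa}
\addcontentsline{toc}{chapter}{Bibliography}

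\bibitem[BaLu]{BaLu} A. Bartels, W. L\"uck,
``Algebraic $K$-theory of reductive $p$-adic groups'', arXiv:2306.03452

\bibitem[BeDe]{BeDe} J. Bernstein, P. Deligne,
``Le `centre' de Bernstein'', pp. 1--32 in: \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984

\bibitem[BDD]{BDD} R. Bezrukavnikov, S. Dawydiak, G. Dobrovolska,
``On the structure of the affine asymptotic Hecke algebras'', with an appendix by R. Bezrukavnikov, A. Braverman and D. Kazhdan,
arXiv:2110.15903

\bibitem[BKK]{BKK} R. Bezrukavnikov, I. Karpov, V. Krylov,
``A geometric realization of the asymptotic affine Hecke algebra'', arXiv:2312.10582

\bibitem[BoWa]{BoWa} A. Borel, N. Wallach,
\emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, Princeton University Press, 1980

\bibitem[BrKa]{BrKa} A. Braverman, D. Kazhdan,
``Remarks on the asymptotic Hecke algebra'', arXiv:1704.03019

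\bibitem[ClCr]{ClCr} P. Clare, T. Crisp,
``Reduced $C^*$-algebras and $K$-theory for reductive $p$-adic groups'', arXiv:2603.29965

\bibitem[Cun1]{Cun1} J. Cuntz,
``Bivariante $K$-Theorie f\"ur lokalkonvexe Algebren und der Chern--Connes-Charakter'', Doc. Math. \textbf{2} (1997), 139--182

\bibitem[Cun2]{Cun2} J. Cuntz,
``Morita invariance in cyclic homology for nonunital algebras'', $K$-Theory \textbf{15} (1998), 301--305

\bibitem[CMR]{CMR} J. Cuntz, R. Meyer, J. Rosenberg,
\emph{Topological and bivariant $K$-theory}, Oberwolfach Seminars \textbf{36}, Birkh\"auser, 2007

\bibitem[CuTh]{CuTh} J. Cuntz, A. Thom,
``Algebraic $K$-theory and locally convex algebras'', Math. Ann. \textbf{334} (2006), 339--371

\bibitem[Daw1]{Daw1} S. Dawydiak,
``The asymptotic Hecke algebra and rigidity'', with an appendix by D. Rumynin, arXiv:2312.11092

\bibitem[Daw2]{Daw2} S. Dawydiak,
``On Braverman--Kazhdan's asymptotic Hecke algebra for inner forms of $\mr{GL}_n$'', arXiv:2606.21313

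\bibitem[Kle]{Kle} A. Kleshchev,
``Affine highest weight categories and affine quasihereditary algebras'', Proc. London Math. Soc. \textbf{110} (2015), 841--882

\bibitem[KoXi]{KoXi} S. Koenig, C. Xi,
``Affine cellular algebras'', Adv. Math. \textbf{229} (2012), 139--182

\bibitem[Kon]{Kon} T. Konno,
``A note on the Langlands classification and irreducibility of induced representations of $p$-adic groups'',
Kyushu J. Math. \textbf{57} (2003), 383--409

\bibitem[Laf]{Laf} V. Lafforgue,
``$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes'', Invent. Math. \textbf{149} (2002), 1--95

\bibitem[Mal]{Mal} B. Malgrange,
\emph{Ideals of differentiable functions}, Oxford University Press, 1966

\bibitem[Mey]{Mey} R. Meyer,
\emph{Local and analytic cyclic homology}, EMS Tracts in Mathematics \textbf{3}, 2007

\bibitem[Pim]{Pim} M. Pimsner,
``A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$'',
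Fields Inst. Commun. \textbf{12} (1997), 189--212

\bibitem[Ren]{Ren} D. Renard,
\emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es \textbf{17}, Soci\'et\'e Math\'ematique de France, 2010

\bibitem[Sol1]{Sol1} M. Solleveld,
``Periodic cyclic homology of reductive $p$-adic groups'', J. Noncommut. Geom. \textbf{3} (2009), 501--558, arXiv:0710.5815

\bibitem[Sol2]{Sol2} M. Solleveld,
``Hochschild homology of reductive $p$-adic groups'', J. Noncommut. Geom. \textbf{18} (2024), arXiv:2203.06435

\bibitem[Sol3]{Sol3} M. Solleveld,
``Group algebras of reductive $p$-adic groups, their representations and their noncommutative geometry'', arXiv:2510.17260

\bibitem[Suz]{Suz} K. Suzuki,
``Trace Paley--Wiener theorem for Braverman--Kazhdan's asymptotic Hecke algebra'', arXiv:2407.02752

\bibitem[Swa]{Swa} R. Swan,
``Projective modules over Laurent polynomial rings'', Trans. Amer. Math. Soc. \textbf{237} (1978), 111--120

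\bibitem[Tab]{Tab} G. Tabuada,
\emph{Noncommutative motives}, University Lecture Series \textbf{63}, American Mathematical Society, 2015

\bibitem[Ton]{Ton} M. T\"onies,
``$K$-theory of rank one reductive $p$-adic groups and Bernstein blocks'', arXiv:2407.14929

\bibitem[Wal]{Wal} J.-L. Waldspurger,
``La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)'', J. Inst. Math. Jussieu \textbf{2} (2003), 235--333

\end{thebibliography}

\end{document}
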